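\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Time Periodic Sound Waves]{Mixed Type Equations and Time Periodic Sound Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth time periodic potential flows for the isentropic compressible Euler equations, in planar annuli and in annular ducts with rigid walls. For every pressure law and almost every ratio of the radii, each acoustic normal mode persists without shocks for a set of amplitudes having density one at zero. The proof treats the wave as a solution of a closed boundary value problem of mixed type on a cylinder.
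\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

One of the oldest questions of gas dynamics, going back to Stokes and Riemann, is whether a sound wave of finite amplitude can last. Can an inviscid gas oscillate periodically in time, as linear acoustics predicts, or must the wave steepen into a shock? At constant entropy, a gas enclosed by rigid walls obeys the Euler equations
\begin{equation}\label{euler}
\rho_t+\dv(\rho u)=0,\qquad u_t+u\cdot\nabla u+\rho^{-1}\nabla p(\rho)=0,
\end{equation}
with $u$ tangent to the walls. We assume that $p$ is smooth, and choose units so that the gas at rest has $\rho=1$ and $p'(1)=1$. Sound waves are the potential flows, $u=\nabla\Phi$.

For a polytropic gas in one dimension the answer is negative. Small periodic waves break \cite{Lax}, and then decay \cite{GL}. Singularities also form from smooth data in $\R^3$ (see \cite{Sideris}, \cite{Chr}). In 1956, however, Maslen and Moore \cite{MM} predicted from a formal expansion that waves spinning around a circular container remain free of shocks. Keller and Millman \cite{KM} gave such expansions for waveguides, and the effect of the geometry was studied further in \cite{OOPC}. These expansions involve small divisors and lose derivatives, and to our knowledge they have not been justified in any container. The closest existence result is that of Temple and Young \cite{TY}, who obtain time periodic solutions in one dimension for nonresonant entropy profiles. By the theorem of Lax, the variation of the entropy is essential there. Our aim is to prove that periodic sound waves exist at constant entropy, in two and three dimensions.

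Consider the duct $a<r<1$, where $(r,\theta,z)$ are cylindrical coordinates. A \textit{normal mode} consists of an integer $n\geq0$, a number $\lambda>0$, and a function $E(r)$ with
\begin{equation}\label{mode}
E''+r^{-1}E'+(\lambda^2-n^2r^{-2})E=0,\qquad E'(a)=E'(1)=0,\qquad E(1)=1.
\end{equation}
For each $\beta\in\R$, the potential $E(r)\sin(n\theta+\beta z-\sigma t)$ with $\sigma^2=\lambda^2+\beta^2$ solves the linearized equations. We will prove the following.

\begin{theorem}\label{thm1}
Let the pressure law $p$ and the number $\beta\in\R$ be given. For almost every $a\in(0,1)$, and for every normal mode, there is a set $\mathcal{A}\subset(0,1)$ with
\[
\lim_{\delta\to0}\delta^{-1}|\mathcal{A}\cap(0,\delta)|=1
\]
such that for each $\eps\in\mathcal{A}$, the equations \eqref{euler} have a $C^\infty$ solution in the closed duct, tangent to the walls, with velocity potential
\[
\Phi=\eps\varphi_\eps(n\theta+\beta z-\sigma_\eps t,\,r).
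\]
Here $\varphi_\eps(x,r)$ is $2\pi$-periodic in $x$, both $\rho$ and $u$ are periodic in $t$, and for every $s$
\[
\|\varphi_\eps-E(r)\sin x\|_{C^s}+\big|\sigma_\eps-\sqrt{\lambda^2+\beta^2}\big|\leq C_s\eps .
\]
\end{theorem}

When $\beta=0$ these are flows in a planar annulus. They are spinning waves if $n\geq1$, and radial standing waves if $n=0$. When $\beta\neq0$ they travel down the duct without change of form. In particular, in almost every annulus the state of rest is a $C^\infty$ limit of nonstationary potential flows which never form a shock and never decay. The radius $a$ is the parameter with which we avoid resonances. For this reason the theorem does not cover the full disc, which is the case computed in \cite{MM}. We also make no claim about amplitudes outside of $\mathcal{A}$.

In the variables $x=n\theta+\beta z-\sigma t$ and $y=\log r$, the linearized equation is
\[
kv_{xx}+v_{yy}=0,\qquad k(y)=n^2-\lambda^2e^{2y},
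\]
on the cylinder $\Omega=\T\times[y_0,0]$, where $\T=\R/2\pi\mathbb{Z}$ and $y_0=\log a$. The Rayleigh quotient for \eqref{mode} gives $\lambda>n$, so the equation is hyperbolic at the outer wall. If $\lambda a<n$ it is elliptic at the inner wall, and we speak of the \textit{mixed case}. This always occurs when $E$ has no zeros. If $\lambda a>n$ we speak of the \textit{hyperbolic case}.

Smooth transonic flows which pass through their domain have been obtained from multiplier estimates for mixed type equations (see \cite{Kuzmin}, \cite{WX}, and for the annulus \cite{WXY}). We start instead from the method of Khuri \cite{Khuri}, which extends that of Friedrichs \cite{Fr} and was designed for local Monge-Amp\`ere equations. Khuri poses a closed problem on a cylinder, assumes that the coefficient which changes sign is suitably monotone, and places an oblique derivative condition on the hyperbolic end (compare \cite{Han}). The boundary terms created by the multiplier then need not vanish, because their sum has a favorable sign. Derivatives in the periodic direction are estimated first, the others are read from the equation, and the result is used in a Nash-Moser iteration. Our coefficient $k$ is monotone, but a rigid wall does not allow us to choose the boundary condition. We therefore use the oblique problem as a reference. In each Fourier mode the true inverse differs from it by an operator of rank one, and all of the small divisors are confined to that term.

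To state the linear result we need some notation. Let $\Omega_h=\T\times[y_*,0]$ be the part of $\Omega$ on which $k\leq0$, and on $[y_*,0]$ put
\[
c=\sqrt{-k},\qquad c_0=c(0),\qquad S(y)=\int_{y_*}^yc,\qquad \alpha=S(0).
\]
Let $(\vartheta,\varpi)=(\pi/4,0)$ in the mixed case and $(\vartheta,\varpi)=(0,1/c(y_0))$ in the hyperbolic case, and set
\[
\mu=\tfrac38(c_0^{-1}-\varpi)+\tfrac{7}{24}n^2(c_0^{-3}-\varpi^3).
\]
We study the boundary value problem given by
\begin{equation}\label{P}
\cP v=\Big(\dv(B\nabla v)+Vv,\ \big((B\nabla v)_2-bv\big)\big|_{\partial\Omega}\Big).
\end{equation}
The coefficients are smooth and real, and $B$ is a symmetric matrix with $B_{22}=1$. We assume that $B_{12}$ is odd in $x$, while $B_{11}$, $V$, and $b$ are even. Write $b_+$ and $b_-$ for the values of $b$ on $y=0$ and $y=y_0$, denote averages in $x$ by a bar, and define
\begin{equation}\label{m}
m=m(V,b)=\bar b_+-c_0\varpi\bar b_-+\frac{c_0}{2}\int_{y_*}^0\frac{\bar V}{c}\,dy .
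\end{equation}
Given $\omega>0$, let $B_\omega=\diag(\omega^2k,1)$, $\hat\alpha=\omega\alpha$, and $\hat\mu=(\mu+m/c_0)/\omega$. Our nonresonance condition is that for integers $l$,
\begin{equation}\label{DC}
\begin{aligned}
|\sin l\hat\alpha|&\geq\kappa l^{-9/8}&&\text{if }l\geq1,\\
|\sin(l\hat\alpha-\vartheta+\hat\mu/l)|&\geq\kappa l^{-9/8}&&\text{if }l\geq1/\kappa .
\end{aligned}
\end{equation}
From now on $\|\cdot\|_s$ denotes the $C^s$ norm.

\begin{theorem}\label{thm2}
Fix $\kappa>0$ and a normal mode with $\lambda a\neq n$. There are constants $N$, $\delta>0$, and $C_s$ with the following property. Suppose that $B=B_\omega$ on $\Omega_h$, that
$|\omega-1|+\|(B-B_\omega,V,b)\|_N\leq\delta$, and that \eqref{DC} holds. Then $\cP$, acting between spaces of smooth functions which are odd in $x$, has kernel and cokernel of the same finite dimension. Moreover for all $s\geq0$,
\begin{equation}\label{tame}
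\|v\|_s\leq C_s\Big(\|\cP v\|_{s+N}+\big(1+\|(B,V,b)\|_{s+N}\big)\|v\|_N\Big).
\end{equation}
\end{theorem}

Several devices from small divisor theory are also used. The straightening of characteristics by a change of variables follows the work on water waves in \cite{PT} and \cite{IP}. The observation that nearby divisors cannot both be small is familiar from \cite{CW} and \cite{BB}. Counterterms are due to Moser \cite{Moser}, and the iteration with an approximate inverse to Zehnder \cite{Zehnder}.

In Section \ref{sec2} we estimate the oblique problem and compare it with the problem for a rigid wall. Theorem \ref{thm2} is proved in Section \ref{sec3}, and Theorem \ref{thm1} in Section \ref{sec4}. Two auxiliary lemmas, one on the normal modes and one on the iteration, are proved in an appendix, Section \ref{sec5}.

\section{Choosing a Reference Boundary Condition}\label{sec2}

In this section we work with a single Fourier mode $v(y)e^{ilx}$, and write $\nu=\omega l$. Constants are uniform for $\omega\in[\frac12,2]$ and $|m|\leq1$, and $\|\cdot\|$ without a subscript is a Hilbert space norm, that of $L^2(y_0,0)$ for functions. The reference condition on the outer wall is $v_y-\omega c_0v_x=0$.

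\begin{lemma}\label{abc}
Let $|\nu|\geq1$, and suppose that
\[
v''-\nu^2kv=f,\qquad v'(y_0)=g_-,\qquad v'(0)-i\nu c_0v(0)=g_+,
\]
with $g_-=0$ in the mixed case. Then
\[
\|v\|+|v(0)|+\varpi|v(y_0)|\leq C|\nu|^{-1}(\|f\|+|g_+|+|g_-|).
\]
\end{lemma}

\begin{proof}
Let $y_1=y_0$ in the mixed case and $y_1=y_0-1$ in the hyperbolic case. We use the multiplier
\[
Mv=-(y-y_1)v'-(\tfrac12+\delta)v+i\Lambda\nu v,
\]
where $\delta$ and $\Lambda$ are positive constants. Since $k'<0$, integration by parts gives
\begin{align*}
\operatorname{Re}\int f\,\overline{Mv}
&=\int(1+\delta)|v'|^2+\nu^2\big(\tfrac12(y-y_1)|k'|+\delta k\big)|v|^2\\
&\quad+\Big[-\tfrac12(y-y_1)(|v'|^2-\nu^2k|v|^2)\\
&\qquad\qquad-(\tfrac12+\delta)\operatorname{Re}v'\bar v+\Lambda\nu\operatorname{Im}v'\bar v\Big]_{y_0}^0 .
\end{align*}
The factor $y-y_1$ can vanish only at a point where $k>0$. Hence for small $\delta$ the interior integral is at least $C^{-1}(\|v'\|^2+\nu^2\|v\|^2)$. At $y=0$ the last boundary term contains $\Lambda c_0\nu^2|v(0)|^2$. For large $\Lambda$, the sum of the terms at $y=0$ is therefore at least $\nu^2|v(0)|^2-C|g_+|^2$. The terms at $y_0$ vanish in the mixed case, and in the hyperbolic case they contribute at least $C^{-1}\nu^2|v(y_0)|^2-C|g_-|^2$. The left side is at most $C\|f\|(\|v'\|+|\nu|\|v\|)$, and the lemma follows.
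\end{proof}

In Theorem \ref{thm2} the principal coefficients are allowed to differ from $B_\omega$ in the elliptic region. We therefore record a weighted gradient there. In the mixed case let $d=\max(y_*-y,0)$ and
\begin{align*}
I_1v&=(v,v(0))\in\cH_1=L^2(y_0,0)\oplus\mathbb{C},\\
I_2v&=(ild^2v,\,d^2v',\,v(y_0))\in\cH_2=L^2(y_0,y_*)^2\oplus\mathbb{C}.
\end{align*}
In the hyperbolic case let $I_1v=(v,v(0),v(y_0))\in\cH_1=L^2(y_0,0)\oplus\mathbb{C}^2$ and $\cH_2=0$. Put $I=(I_1,I_2)$ and $\cH=\cH_1\oplus\cH_2$. For $\zeta\in\mathbb{C}$ and $h=(h_1,h_2)\in\cH$, consider the problem of finding $v\in H^1(y_0,0)$ with
\begin{equation}\label{weak}
Q_\zeta(v,w):=-\int(v'\bar w'+\nu^2kv\bar w)+\zeta v(0)\bar w(0)=\langle h,Iw\rangle
\end{equation}
for all $w\in H^1(y_0,0)$. If $\zeta$ is not real, a solution of the homogeneous problem has $v(0)=v'(0)=0$, so \eqref{weak} is uniquely solvable. Define $R_lh=Iv$, where $v$ is the solution for $\zeta=i\nu c_0$. The adjoint $R_l^*$ is obtained in the same way from $\zeta=-i\nu c_0$. We claim that for $|\nu|\geq1$,
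\begin{equation}\label{R}
\|R_lh\|+\|R_l^*h\|\leq C(|l|^{-1}\|h_1\|+\|h_2\|).
\end{equation}

In the hyperbolic case this is Lemma \ref{abc}, applied with $\pm\nu$. In the mixed case take $w=d^2v$ in \eqref{weak}, and let $\Gamma^2=\|dv'\|^2+\nu^2\|d^{3/2}v\|^2$. We have $k\geq C^{-1}d$ on $[y_0,y_*]$. Furthermore $\|I_2v\|$, $\|I_2w\|$, and $|l|\|I_1w\|$ are all at most $C\Gamma$. It follows that
\begin{equation}\label{ell}
\|I_2v\|\leq C\Gamma\leq C\big(\|v\|_{L^2(y_0,y_*)}+|l|^{-1}\|h_1\|+\|h_2\|\big).
\end{equation}
Together with Lemma \ref{abc} this proves \eqref{R} for $h\in\cH_1$. By duality, $\|I_1v\|\leq C|l|^{-1}\|h\|$ for every $h\in\cH$ and both signs of $\zeta$. A second use of \eqref{ell} now gives \eqref{R} in general.

To restore the wall we need a real solution $e_\nu$ of $e''=\nu^2ke$ with $e'(y_0)=0$. It may be normalized so that as $\nu\to+\infty$ through real values,
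\begin{align}
e_\nu&=c^{-1/2}\cos(\nu S-\vartheta)+O(\nu^{-1}c^{-7/2}),\label{wkb1}\\
e_\nu'(0)&=-\nu c_0^{1/2}\sin(\nu\alpha-\vartheta+\mu/\nu)+O(\nu^{-1}).\label{wkb2}
\end{align}
In the hyperbolic case \eqref{wkb1} holds on the whole interval. In the mixed case it holds for $y\geq y_*+C\nu^{-2/3}$, with any fixed $C>0$, and
\begin{equation}\label{wkb3}
\int_{y_0}^{y_*+C\nu^{-2/3}}e_\nu^2=O(\nu^{-1/3}).
\end{equation}
These formulas are classical (\cite[Chapters 10 and 11]{Olver}, \cite[Sections 10.19 and 10.20]{NIST}). In the mixed case $e_\nu$ is $(\pi\nu/2)^{1/2}J_{\nu n}(\nu\lambda e^y)$, plus a multiple of $Y_{\nu n}(\nu\lambda e^y)$ which is exponentially small in $C^1[y_0,0]$. Then \eqref{wkb2} is Debye's expansion, while \eqref{wkb1} and \eqref{wkb3} come from the uniform Airy approximation. In the hyperbolic case $w=c^{-1/2}e_\nu'$ vanishes at $S=0$ and solves
\begin{equation}\label{liouville}
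w_{SS}+(\nu^2-P)w=0,\qquad P=\Big(\frac{3}{4c^2}+\frac{7n^2}{4c^4}\Big)\frac{dc}{dS},\qquad \frac{dc}{dS}=1+\frac{n^2}{c^2}.
\end{equation}
The formulas are then the Liouville-Green approximation, since $\mu=-\frac12\int_0^\alpha P\,dS$.

We note two consequences. Put $\mathbf{e}_l=Ie_{|\nu|}$. The test function $d^2e_{|\nu|}$ vanishes at $y=0$, so \eqref{ell} applies to $e_{|\nu|}$ with $h=0$. Thus
\begin{equation}\label{ebound}
\|\mathbf{e}_l\|\leq C,\qquad \|I_2e_{|\nu|}\|\leq C|l|^{-1/6}.
\end{equation}
Secondly, for $f\in C^1[y_0,0]$,
\begin{equation}\label{equi}
\int_{y_0}^0fe_\nu^2=\frac12\int_{y_*}^0\frac fc+O(\nu^{-1/3}\|f\|_1).
\end{equation}
Indeed, in the mixed case $c$ is comparable to $(y-y_*)^{1/2}$. The error in \eqref{wkb1}, and the interval in \eqref{wkb3}, each contribute $O(\nu^{-1/3})$. So does the integral of $fc^{-1}\cos(2\nu S-2\vartheta)$, after one integration by parts. In the hyperbolic case all errors are $O(\nu^{-1})$.

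Now take $\zeta=m$. For $l\neq0$ write $e=e_{|\nu|}$, and define
\[
D_l=e'(0)-me(0),\qquad \Theta_l=|l|\hat\alpha-\vartheta+\hat\mu/|l|.
\]
By \eqref{wkb1} and \eqref{wkb2},
\begin{equation}\label{D}
D_l=-|\nu|c_0^{1/2}\sin\Theta_l+O(|l|^{-1}).
\end{equation}
If \eqref{DC} holds, there is consequently an $l_0$, depending only on $\kappa$ and the mode, such that $|D_l|\geq C^{-1}|l|^{-1/8}$ for $|l|>l_0$. Let $v^o$ be the solution of \eqref{weak} for $\zeta=i\nu c_0$. Choosing $w=e$ gives
\[
v^o(0)\big(i\nu c_0e(0)-e'(0)\big)=\langle h,\mathbf{e}_l\rangle .
\]
Since $Q_m(e,w)=-D_l\bar w(0)$, the unique solution for $\zeta=m$ is
\[
v=v^o+D_l^{-1}(m-i\nu c_0)v^o(0)\,e.
\]
Denote it by $G_lh$, and put $K_l=IG_l$. As $|i\nu c_0e(0)-e'(0)|$ is comparable to $|\nu|$, we obtain for $|l|>l_0$
\begin{equation}\label{K}
K_l=R_l+\gamma_l\langle\,\cdot\,,\mathbf{e}_l\rangle\mathbf{e}_l,\qquad |\gamma_l|\leq C|D_l|^{-1}\leq C|l|^{1/8}.
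\end{equation}
For $|l|\leq l_0$ we define $G_l$ and $K_l$ by using $\zeta=m+i$ instead. These finitely many operators are uniformly bounded.

\section{Proof of Theorem \ref{thm2}}\label{sec3}

We allow complex valued functions, and ignore parity until the end. Let $\cP'$ be obtained from $\cP$ by replacing $b_+v$ with $b_+v+i\Pi v$ on $y=0$, where $\Pi$ is the projection onto the modes $|l|\leq l_0$. We will show that $\cP'$ is invertible.

Let $I$, $G$, and $K$ act on each Fourier mode as in Section \ref{sec2}. The weak form of $\cP v=(f,g)$ is
\[
\int_\Omega(-B\nabla v\cdot\nabla\bar w+Vv\bar w)+\Big[\int_\T bv\bar w\Big]_{y_0}^0=\int_\Omega f\bar w-\Big[\int_\T g\bar w\Big]_{y_0}^0 .
\]
Its right side is $\int_\T\langle\mathbf{f},Iw\rangle$, where $\mathbf{f}$ has the entries $f$, $-g_+$, and $g_-$, and zeros in the gradient positions. Its left side differs from the sum of the forms $Q_m$ by $\int_\T\langle WIv,Iw\rangle$. Here $W(x)$ is the operator on $\cH$ which multiplies $v$ by $V$, $v(0)$ by $b_+-m$, $v(y_0)$ by $-b_-$, and the weighted gradient by $-d^{-4}(B-B_\omega)$. Therefore $\cP'v=(f,g)$ if and only if
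\begin{equation}\label{BS}
v=Gh,\qquad (1+WK)h=\mathbf{f}.
\end{equation}

The operator $W(x)$ preserves $\cH_1$ and $\cH_2$. Let $W_j$ be its $j$th Fourier coefficient, and let $|W_j|$ be the norm of $W_j$ plus the $C^1$ norm of the $j$th Fourier coefficient of $V$. Since $B-B_\omega$ vanishes to infinite order at $y_*$, we have for every $s$
\begin{equation}\label{W}
|W_j|\leq C_s\langle j\rangle^{-s}\|(B-B_\omega,V,b)\|_{s+4},\qquad\langle j\rangle=1+|j|.
\end{equation}
Although $K$ may be unbounded, the next lemma shows that $KWK$ is bounded.

\begin{lemma}\label{KWK}
For all integers $l$ and $l'$,
\[
\|K_lW_{l-l'}K_{l'}\|\leq C\langle l-l'\rangle|W_{l-l'}|.
\]
\end{lemma}

\begin{proof}
Put $j=l-l'$. If $|l|$ is bounded, or if $|j|\geq|l|^{1/2}$, then $\langle l\rangle+\langle l'\rangle\leq C\langle j\rangle^2$, and the bound $\|K_l\|\leq C\langle l\rangle^{1/8}$ suffices. So assume that $|l|$ is large and $|j|<|l|^{1/2}$, and expand the product by means of \eqref{K}. The term $R_lW_jR_{l'}$ is bounded by $C|W_j|$. By \eqref{R} and \eqref{ebound},
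\[
\|R_lW_j\mathbf{e}_{l'}\|+\|R_{l'}^*W_j^*\mathbf{e}_l\|\leq C|l|^{-1/6}|W_j|,
\]
which controls the two cross terms. It remains to estimate $\gamma_l\gamma_{l'}\langle W_j\mathbf{e}_{l'},\mathbf{e}_l\rangle$.

Suppose that $j\neq0$. The first condition in \eqref{DC} gives
\[
|\sin\Theta_l|+|\sin\Theta_{l'}|\geq|\sin(\Theta_l-\Theta_{l'})|\geq\kappa|l|^{-9/16}-C|l|^{-1}.
\]
By \eqref{D}, one of $|D_l|$ and $|D_{l'}|$ is then at least $C^{-1}|l|^{7/16}$, so $|\gamma_l\gamma_{l'}|\leq C$.

Suppose that $j=0$. If $|D_l|\geq1$ then $\gamma_l$ is bounded. Otherwise $|\sin\Theta_l|\leq C/|l|$, and so $e_{|\nu|}(0)^2=c_0^{-1}+O(|l|^{-1})$. In the hyperbolic case we also have $e_{|\nu|}(y_0)^2=\varpi+O(|l|^{-1})$. Now \eqref{ebound} and \eqref{equi} yield
\begin{equation}\label{diag}
\langle W_0\mathbf{e}_l,\mathbf{e}_l\rangle=\frac12\int_{y_*}^0\frac{\bar V}{c}+\frac{\bar b_+-m}{c_0}-\varpi\bar b_-+O(|l|^{-1/3}|W_0|).
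\end{equation}
The main terms cancel by the definition \eqref{m} of $m$. Since $|\gamma_l|^2\leq C|l|^{1/4}$, the lemma follows.
\end{proof}

We first estimate derivatives in the $x$-direction. Let $\|h\|_{(s)}^2=\sum_l\langle l\rangle^{2s}\|h_l\|^2$, where $h_l$ now denotes a Fourier coefficient, and let $M_s=1+\|(B,V,b)\|_{s+N}$ with $N$ large and fixed. By \eqref{W} and Lemma \ref{KWK}, the entries of $T=WKWK$ satisfy $\|T_{ll'}\|\leq t_{l-l'}$, where
\[
\sum_jt_j\leq\tfrac14,\qquad\sum_j\langle j\rangle^st_j\leq C_sM_s,
\]
provided that $\delta$ is small. Since $\langle l\rangle^s\leq2\langle l'\rangle^s+C_s\langle l-l'\rangle^s$, Young's inequality gives
\[
\|Th\|_{(0)}\leq\tfrac14\|h\|_{(0)},\qquad\|Th\|_{(s)}\leq\tfrac12\|h\|_{(s)}+C_sM_s\|h\|_{(0)}.
\]
By induction, $\|T^jh\|_{(s)}\leq2^{-j}(\|h\|_{(s)}+2jC_sM_s\|h\|_{(0)})$. The Neumann series for $(1-T)^{-1}$ thus converges in all of these norms, with $\delta$ independent of $s$. It follows that $1+WK$ is invertible on $C^\infty(\T;\cH)$, with inverse $(1-WK)(1-T)^{-1}$. Hence \eqref{BS} has a unique solution, and
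\begin{equation}\label{xest}
\|Iv\|_{(s)}\leq C_s\big(\|\mathbf{f}\|_{(s+1)}+M_{s+1}\|\mathbf{f}\|_{(1)}\big).
\end{equation}

We turn to the $y$-direction. Taking $w=v$ in \eqref{weak} shows that the norm of $G_l\colon\cH\to H^1$ grows at most polynomially. So $v\in C^\infty(\T;H^1(y_0,0))$. Because $B_{22}=1$, the equation expresses $v_{yy}$ in terms of $f$, $v_{xx}$, $v_{xy}$, and lower derivatives. Repeated use of this shows that $v$ is smooth on $\Omega$, and the product estimate gives
\[
\|v_{yy}\|_{H^s}\leq\|f\|_{H^s}+C_s\big(\|v_x\|_{H^{s+1}}+\|v\|_{H^{s+1}}+M_s\|v\|_2\big).
\]
For any $\delta'>0$ we have the interpolation inequality
\[
\|v_x\|_{H^{s+1}}+\|v\|_{H^{s+1}}\leq\delta'\|v\|_{H^{s+2}}+C_{s,\delta'}\|v\|_{(s+2)}.
\]
Consequently $\|v\|_{H^{s+2}}\leq C_s(\|f\|_{H^s}+\|v\|_{(s+2)}+M_s\|v\|_2)$. Together with \eqref{xest} and the Sobolev embedding this proves \eqref{tame} for $\cP'$, after $N$ is increased. It then holds for $\cP$, since $\|(\cP-\cP')v\|_s\leq C_s\|v\|_0$.

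Finally, $\cP'$ commutes with the reflection $x\mapsto-x$, so it is invertible on odd functions. As $\cP-\cP'$ has finite rank, $\cP$ has index zero there. The same is true on real functions because $\cP$ is real. This proves Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1}}\label{sec4}

The normal modes are labeled by $n$ and by the number $j$ of zeros of $E$, with $(n,j)\neq(0,0)$. There are countably many labels, so we may fix one. Then $\lambda$, $\alpha$, and $\mu$ are functions of $a$, and the simple eigenvalue $\lambda(a)$ is analytic. The following is proved in the Appendix.

\begin{lemma}\label{nonres}
For all $a$ outside of a countable set, $\lambda a\neq n$, $\alpha'(a)\neq0$, and for each integer $l\geq2$ the problem $v''=l^2kv$, $v'(y_0)=v'(0)=0$ has only the zero solution.
\end{lemma}

We will twice use an elementary observation. Let $\hat\alpha$ and $\hat\mu$ be Lipschitz functions on a bounded interval, with $\hat\alpha$ monotone and its slope bounded away from zero. For large $l$, both phases in \eqref{DC} are then monotone with slope comparable to $l$. Hence
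\begin{equation}\label{meas}
\big|\{\text{one of the two sines in \eqref{DC} has modulus less than }l^{-9/8}\}\big|\leq Cl^{-9/8}.
\end{equation}
Let $\Sigma_\kappa$ be the set of radii as in Lemma \ref{nonres} for which $(\hat\alpha,\hat\mu)=(\alpha(a),\mu(a))$ satisfies \eqref{DC} with the right sides doubled. By \eqref{meas} and the Borel-Cantelli lemma, the union of the $\Sigma_\kappa$ for $\kappa=\frac12,\frac13,\dots$ has full measure. It is therefore enough to fix $\kappa$ and $a_0\in\Sigma_\kappa$, and to prove the theorem for almost every $a\in\Sigma_\kappa$ near $a_0$. From now on $\Omega$, $k$, $c$, $S$, and the formulas defining $m$, $\hat\alpha$, $\hat\mu$ refer to $a_0$. A subscript $a$ indicates the corresponding object for the radius $a$.

We begin by writing down the nonlinear problem. Let $\varrho$ be the inverse function of the enthalpy $\int_1^\rho p'(s)s^{-1}ds$, so that $\varrho(0)=\varrho'(0)=1$. The second equation in \eqref{euler} holds if $u=\nabla\Phi$ and $\rho=\varrho(-\Phi_t-\frac12|\nabla\Phi|^2)$. For $\Phi=\eps\varphi(x,y)$ with $y=\log r$, this reads
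\[
\rho=\varrho\Big(\eps\sigma\varphi_x-\frac{\eps^2}{2r^2}\big[(n^2+\beta^2r^2)\varphi_x^2+\varphi_y^2\big]\Big).
\]
Conservation of mass and the wall condition become $\dv J=0$, and $J_2=0$ on the boundary, where
\[
J_1=\rho(n^2+\beta^2r^2)\varphi_x-\sigma r^2\,\frac{\rho-1}{\eps},\qquad J_2=\rho\varphi_y .
\]
The flux $J$ is smooth in all of its arguments, including at $\eps=0$, where it equals $\big((n^2-(\sigma^2-\beta^2)r^2)\varphi_x,\varphi_y\big)$. Direct differentiation shows that the matrix $A=\partial J/\partial(\nabla\varphi)$ is symmetric. We transfer the problem to the fixed cylinder $\Omega$ by setting $\log r=(\log a/\log a_0)y$ and transforming $J$ as a vector density. This preserves the form of the equations and the symmetry of $A$. We take $\varphi$ odd in $x$. We also introduce a counterterm $\tau\in\R$, by changing the condition on $y=0$ to
\[
J_2-\tau(\varphi-\sin x)=0 .
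\]
It will be removed at the end of the proof.

In order to apply Theorem \ref{thm2} we must straighten the characteristics. Let $Z=(Z_1,Z_2)$ be a small vector field on $\Omega_h$, with $Z_1$ odd and $Z_2$ even in $x$, and with $Z_2=0$ on $\Omega_h\cap\partial\Omega$. Call fields with these parity and boundary conditions \textit{admissible}. Let $\mathcal{E}$ be a linear extension operator from $\Omega_h$ to $\Omega$, acting in $y$ alone and bounded in every $C^s$ norm \cite{Seeley}. In the mixed case we cut it off so that extensions vanish near $y_0$. Then $\psi=\mathrm{id}+\mathcal{E}Z$ is a diffeomorphism of $\Omega$. Define $\chi>0$ and $B$ by
\[
\chi^2B=(\det D\psi)\,D\psi^{-1}(A\circ\psi)D\psi^{-T},\qquad B_{22}=1,
\]
and put
\begin{gather*}
V=-\chi^{-1}\dv(B\nabla\chi),\\
b_-=\chi^{-1}(B\nabla\chi)_2,\qquad b_+=\chi^{-1}(B\nabla\chi)_2+\tau\chi^{-2}\partial_x\psi_1 .
\end{gather*}
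These have the parities required in \eqref{P}. Our unknown is $U=(\varphi,Z,\sigma,a,\tau)$, and we define $F(U,\eps)=(F_1,F_2,F_3,F_4)$ by
\begin{align*}
F_1&=\Big(\dv J,\ J_2|_{y=y_0},\ \big(J_2-\tau(\varphi-\sin x)\big)|_{y=0}\Big),\\
F_2&=\int_\T\varphi(x,0)\sin x\,dx,\qquad F_3=(B_{12},B_{11})|_{\Omega_h},\qquad F_4=m(V,b).
\end{align*}
The substitution $\dot\varphi\circ\psi=v/\chi$ shows that
\begin{equation}\label{conj}
\partial_\varphi F_1=T_2\,\cP\,T_1 .
\end{equation}
Here $T_1\dot\varphi=\chi\cdot(\dot\varphi\circ\psi)$. The operator $T_2$ multiplies by $\chi/\det D\psi$ in the interior and by $\chi/\partial_x\psi_1$ on the boundary, and then composes with $\psi^{-1}$. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame maps \cite[Part II, Section 2]{Hamilton}. This means that they and their derivatives locally obey estimates which lose a fixed number of derivatives and are linear in the highest norm. The same is therefore true of $F$, $T_1^{\pm1}$, and $T_2^{\pm1}$.

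At $\eps=0$ there is a family of explicit states $U_q$, indexed by $q=(a,\tau)$ near $q_0=(a_0,0)$. Take $\varphi=E_a\sin x$ and $\sigma^2=\lambda(a)^2+\beta^2$. Put $\omega(q)=\alpha(a)/\alpha(a_0)$, and take $Z=(0,Z_2(y))$ such that the function $Y=(\log a/\log a_0)\psi_2$ satisfies
\[
S_a(Y(y))=\omega(q)S(y),\qquad y_*\leq y\leq0 .
\]
This determines $Y$ smoothly in $(a,y)$. In the mixed case the reason is that $S_a^{2/3}$ is smooth up to the zero of $k_a$, with positive derivative. We find $\chi=(Y')^{-1/2}$ and $B=\diag((Y')^2k_a(Y),1)$. Hence
\[
F(U_q,0)=\big(0,\ \pi,\ (0,\omega(q)^2k),\ m(q)\big)
\]
for a smooth function $m(q)$ with $\partial_\tau m=Y'(0)>0$. Since $\alpha'(a_0)\neq0$ and $\partial_\tau\omega=0$, the map $q\mapsto(\omega(q),m(q))$ is a local diffeomorphism. At $q_0$ we have $B=\diag(k,1)$ on all of $\Omega$, and $V=b=0$.

Let $\hat\alpha(q)$ and $\hat\mu(q)$ be the numbers associated with $(\omega(q),m(q))$. We claim that
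\begin{equation}\label{ident}
\hat\alpha(a,0)=\alpha(a),\qquad\hat\mu(a,0)=\mu(a).
\end{equation}
The first identity is the definition of $\omega$. For the second, let $l\to\infty$ through real values with $l\alpha(a)-\vartheta\in2\pi\mathbb{Z}$. Let $\tilde e$ be the solution in \eqref{wkb1} for the radius $a$ and the frequency $l$, and put $v=\omega^{1/2}\chi\cdot(\tilde e\circ Y)$. Then $v$ satisfies \eqref{wkb1}, \eqref{wkb3}, and \eqref{ebound} with $\nu=\omega l$. It solves the $l$th mode of the homogeneous problem for $\cP$, except on the outer wall, where \eqref{wkb2} gives
\[
g:=v'(0)-b_+v(0)=(\omega Y'(0))^{1/2}\tilde e'(0)\longrightarrow-\omega c_0^{1/2}\mu(a).
\]
Testing the weak form against $e_\nu$ yields
\[
-D_lv(0)+\langle W_0Iv,\mathbf{e}_l\rangle=-g\,e_\nu(0).
\]
The inner product tends to zero by the calculation in \eqref{diag}. Both $v(0)$ and $e_\nu(0)$ tend to $c_0^{-1/2}$, and $D_l\to-\omega c_0^{1/2}\hat\mu(a,0)$ by \eqref{D}. This proves \eqref{ident}.

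Let $\mathcal{D}$ be the set of $q$ in a small closed disc about $q_0$ for which $(\hat\alpha(q),\hat\mu(q))$ satisfies \eqref{DC}. It contains $q_0$. For $q\in\mathcal{D}$ we will solve
\begin{equation}\label{Fq}
\cF_q(w):=F(U_q+w,\eps)-F(U_q,0)=0 .
\end{equation}
For this we need the derivative of $F_3$ with respect to $Z$. Write a variation as $\dot Z=D\psi\,X$, where $X=(\xi,\eta)$ is admissible. Then
\begin{equation}\label{lie}
\dot B=\mathcal{L}_XB-(\mathcal{L}_XB)_{22}B,\qquad\mathcal{L}_XB=X\cdot\nabla B-DX\,B-B\,DX^T .
\end{equation}
When $B=B_\omega$, the entries $(\dot B_{12},\dot B_{11})$ are
\[
\mathcal{C}X=\big(-\xi_y-\omega^2k\eta_x,\ \ \omega^2(2k\eta_y+k'\eta-2k\xi_x)\big).
\]

\begin{lemma}\label{conf}
Assume the first condition in \eqref{DC}. Given smooth functions $f_1$ and $f_2$ on $\Omega_h$, odd and even in $x$ respectively, there are a unique smooth admissible $X$ and a unique $\varsigma\in\R$ with
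\[
\mathcal{C}X+(0,2\varsigma\omega^2k)=(f_1,f_2).
\]
Moreover $\|X\|_s+|\varsigma|\leq C_s\|(f_1,f_2)\|_{s+N}$ for a fixed $N$, uniformly for $\omega$ near $1$.
\end{lemma}

\begin{proof}
In the mixed case, subtract $yf_2(x,y_*)/(y_*\omega^2k'(y_*))$ from $\eta$. This reduces us to data for which $f_2$ vanishes at $y_*$. In both cases we may then write $f_2=2\omega^2kf_3$ with $f_3$ smooth. The functions $\xi$ and $\omega c\eta$ are the odd and even parts of $\Xi=\xi+\omega c\eta$, and the system is equivalent to
\[
\Xi_y-\omega c\,\Xi_x=-f_1+\omega c(f_3-\varsigma).
\]
As $c\eta$ vanishes at $y_*$ and at $0$, the function $\Xi$ must be odd on both of these circles. Integration along characteristics gives
\[
\Xi(x,0)=\Xi(x+\hat\alpha,y_*)+H(x)-\varsigma\hat\alpha,
\]
where $H$ is determined by $f_1$ and $f_3$. Let $\Xi(x,y_*)=\sum_{l\geq1}\Xi_l\sin lx$, and let $\sum_{l\geq0}H_l\cos lx$ be the even part of $H$. The requirement is that $\varsigma\hat\alpha=H_0$ and $\Xi_l\sin l\hat\alpha=-H_l$. By \eqref{DC} this has a unique solution, and $\varsigma$ and all $x$-derivatives of $\xi$ satisfy the asserted bounds.

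The remaining derivatives are found from
\[
\xi_y=-f_1-\omega^2k\eta_x,\qquad\eta=\frac1c\int_{y_*}^ycg,\qquad\eta_y=g-\frac{c'}{c}\eta,
\]
where $g=\xi_x+f_3-\varsigma$. In the mixed case $c=(y-y_*)^{1/2}c_1$ with $c_1$ smooth and positive, so that
\[
\frac{\eta}{y-y_*}=\frac1{c_1}\int_0^1t^{1/2}(c_1g)\big(x,y_*+t(y-y_*)\big)\,dt .
\]
In both cases, therefore, $\eta$ and $\eta_y$ are bounded in $C^i$ with respect to $y$ by the same norm of $g$. Thus each additional $y$-derivative of $X$ costs at most one $x$-derivative of $X$ or one derivative of the data. The estimate follows by induction.
\end{proof}

\begin{lemma}\label{approx}
There is an $N$ with the following property, if the disc containing $\mathcal{D}$ is small. For $q\in\mathcal{D}$, and for $\|w\|_N$ and $\eps$ small, there is an invertible linear operator $L$ with
\begin{align}
\|(\cF_q'(w)-L)h\|_0&\leq C\|\cF_q(w)\|_N\|h\|_N,\label{L1}\\
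\|h\|_s&\leq C_s\big(\|Lh\|_{s+N}+\|w\|_{s+N}\|Lh\|_N\big)\label{L2}
\end{align}
for all $s\geq0$. The constants do not depend on $q$ or $\eps$.
\end{lemma}

\begin{proof}
Subtract from $(B_{12},B_{11})$ the extension by $\mathcal{E}$ of the third component of $\cF_q(w)$, and subtract the fourth component from $b_+$. The resulting operator $\widetilde{\cP}$ has principal coefficients $B_{\omega(q)}$ on $\Omega_h$, and its number \eqref{m} is $m(q)$. So Theorem \ref{thm2} applies to it. Define $L$ by making two changes in $\cF_q'(w)$. Replace $\cP$ by $\widetilde{\cP}$ in \eqref{conj}, and replace $B$ by $B_{\omega(q)}$ in the formula \eqref{lie} for $\partial_ZF_3$. The coefficients change by amounts controlled by $\cF_q(w)$, which gives \eqref{L1}.

Since $F_1$ does not depend on $Z$, the part of $L$ which sends $(\dot\varphi,\dot Z)$ to the first and third components is triangular. Its diagonal entries have index $0$ and $-1$, by Theorem \ref{thm2} and Lemma \ref{conf}. There remain three scalar unknowns and two scalar equations. Hence $L$ has index zero. Estimating first $\dot\varphi$ and then $\dot Z$, we also find
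\begin{equation}\label{L3}
\|h\|_s\leq C_s\big(\|Lh\|_{s+N}+(1+\|w\|_{s+N})\|h\|_N\big).
\end{equation}

Next we show that $L_0=\partial_UF(U_{q_0},0)$ is injective. Suppose that $L_0h=0$, and let $\dot q$ be the $(a,\tau)$-component of $h$. Then $h'=h-\partial_qU_q\,\dot q$ has the form $(\dot\varphi,X,\dot\sigma,0,0)$, and
\[
L_0h'=-\big(0,\ 0,\ (0,2\dot\omega k),\ \dot m\big),
\]
where $(\dot\omega,\dot m)$ is the derivative of $(\omega(q),m(q))$ along $\dot q$. The first component says that
\[
k\dot\varphi_{xx}+\dot\varphi_{yy}+2\sigma\dot\sigma e^{2y}E\sin x=0,
\]
with Neumann conditions. Integration against $E\sin x$ gives $\dot\sigma=0$. By Lemma \ref{nonres} the function $\dot\varphi$ is then a multiple of $E\sin x$, and by the second component it vanishes. The third component and Lemma \ref{conf} give $X=0$ and $\dot\omega=0$. So $h'=0$, and therefore $\dot m=0$. It follows that $\dot q=0$ and $h=0$.

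We claim that for some integer $i$, the inequality $\|h\|_N\leq i\|Lh\|_i$ holds whenever $q\in\mathcal{D}$ and $|q-q_0|+\|w\|_i+\eps\leq1/i$. If not, there are operators $L_i$, whose data converge in $C^\infty$ to those of $L_0$, and elements $h_i$ with $\|h_i\|_N=1$ and $L_ih_i\to0$ in $C^\infty$. By \eqref{L3} the $h_i$ are bounded in every norm. A subsequence then converges to a nonzero element of the kernel of $L_0$, which is impossible. The claim shows that $L$ is injective, and hence invertible. Inserting it into \eqref{L3} and increasing $N$, we obtain \eqref{L2}.
\end{proof}

We use the following form of the Nash-Moser theorem, for maps between the spaces above. Since the uniformity of the constants matters, a proof is included in the Appendix.

\begin{lemma}\label{NM}
Let $\cF$ be a smooth map on $\{\|w\|_N\leq\delta\}$, and let $\eps>0$. Suppose that for $w$ and $w+h$ in this set,
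\[
\|\cF'(w)h\|_0\leq C\|h\|_N,\qquad\|\cF(w+h)-\cF(w)-\cF'(w)h\|_0\leq C\|h\|_N^2 .
\]
Suppose also that for each such $w$ there is an $h_w$ with
\begin{gather*}
\|\cF(w)\|_s+\|h_w\|_s\leq C_s(\eps+\|w\|_{s+N})\quad\text{for all }s,\\
\|h_w\|_0\leq C\|\cF(w)\|_N,\qquad\|\cF(w)+\cF'(w)h_w\|_0\leq C\|\cF(w)\|_N\|h_w\|_N .
\end{gather*}
If $\eps\leq\eps_0$, then $\cF$ has a smooth zero with $\|w\|_s\leq C_s'\eps$ for all $s$. Here $\eps_0>0$ and $C_s'$ depend only on $N$, $\delta$, $C$, and the sequence $C_s$.
\end{lemma}

The map $\cF_q$ satisfies these hypotheses uniformly for $q\in\mathcal{D}$, once $N$ is large. The estimates on $\cF_q$ hold because $F$ is smooth tame and $\cF_q$ vanishes when $(w,\eps)=0$. Those on $h_w=-L^{-1}\cF_q(w)$ then follow from Lemma \ref{approx}. For each small $\eps$ we thus obtain solutions $w_q$ of \eqref{Fq} with $\|w_q\|_s\leq C_s\eps$.

These solutions are Lipschitz in $q$. To see this let $q,q'\in\mathcal{D}$ and $h=w_{q'}-w_q$. On the whole disc we have
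\[
\partial_q\cF_q(w_{q'})=\big(\partial_UF(U_q+w_{q'},\eps)-\partial_UF(U_q,0)\big)\partial_qU_q=O(\eps)
\]
in every norm, with $w_{q'}$ held fixed. Hence $\|\cF_q(w_{q'})\|_N\leq C\eps|q-q'|$. By \eqref{L1}, $L=\cF_q'(w_q)$ at the zero $w_q$. So \eqref{L2}, Taylor's formula, and interpolation give, for some $N'$,
\[
\|h\|_0\leq C\eps|q-q'|+C\|h\|_{N'}^2\leq C\eps|q-q'|+C\|h\|_0\|h\|_{2N'} .
\]
Since $\|h\|_{2N'}\leq C\eps$, we conclude that $\|h\|_0\leq C\eps|q-q'|$.

We can now remove the counterterm. Let $\Delta(q)$ be the $(a,\tau)$-component of $w_q$. Its supremum and its Lipschitz constant are $O(\eps)$, and we extend it from $\mathcal{D}$ to $\R^2$ with such bounds. Fix a small closed interval $\mathcal{I}$ centered at $a_0$. For $a\in\mathcal{I}$, the contraction principle gives a unique solution $q_\eps(a)$ of
\[
q+\Delta(q)=(a,0),
\]
and $q_\eps(a)-(a,0)$ is $O(\eps)$ in the Lipschitz norm. Suppose that $q=q_\eps(a)$ belongs to $\mathcal{D}$. Then $U=U_q+w_q$ has inner radius $a$, has $\tau=0$, and satisfies $F_1(U,\eps)=0$. It therefore gives a solution of the Euler equations and the wall conditions, for which
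\begin{equation}\label{final}
\|\varphi-E_a\sin x\|_s+\big|\sigma-\sqrt{\lambda(a)^2+\beta^2}\big|\leq C_s\eps\quad\text{for all }s .
\end{equation}

It remains to see how often $q_\eps(a)\in\mathcal{D}$. Let $a\in\Sigma_\kappa\cap\mathcal{I}$. By \eqref{ident}, the phases in \eqref{DC} at $q_\eps(a)$ differ by at most $Cl\eps$ from those for $(\alpha(a),\mu(a))$. By the definition of $\Sigma_\kappa$, the inequalities \eqref{DC} therefore hold at $q_\eps(a)$ for $l\leq C^{-1}\eps^{-8/17}$. For larger $l$ we apply \eqref{meas} to the functions $\hat\alpha(q_\eps(a))$ and $\hat\mu(q_\eps(a))$, and sum. The result is
\[
\big|\{a\in\Sigma_\kappa\cap\mathcal{I}\mid q_\eps(a)\notin\mathcal{D}\}\big|\leq C\eps^{1/17}.
\]
Let $\mathcal{N}_a$ be the set of $\eps\in(0,\eps_0)$ for which there is no solution with radius $a$ satisfying \eqref{final}. By the Arzel\`a-Ascoli theorem, the set of pairs $(a,\eps)$ with $\eps\in\mathcal{N}_a$ is relatively open, and so it is measurable. Fubini's theorem gives
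\[
\int_{\Sigma_\kappa\cap\mathcal{I}}\int_{\mathcal{N}_a}\frac{d\eps}{\eps}\,da\leq C\int_0^{\eps_0}\eps^{1/17}\frac{d\eps}{\eps}<\infty .
\]
For almost every $a\in\Sigma_\kappa\cap\mathcal{I}$ the inner integral is finite, and then
\[
\delta^{-1}|\mathcal{N}_a\cap(0,\delta)|\leq\int_{\mathcal{N}_a\cap(0,\delta)}\frac{d\eps}{\eps}\longrightarrow0\quad\text{as }\delta\to0 .
\]
Theorem \ref{thm1} follows with $\mathcal{A}=(0,\eps_0)\setminus\mathcal{N}_a$.

\section{Appendix}\label{sec5}

Here we supply the two proofs which were postponed in Section \ref{sec4}.

\begin{proof}[Proof of Lemma \ref{nonres}]
Differentiating the Rayleigh quotient for \eqref{mode} gives
\[
\frac{d\lambda^2}{da}\int_a^1E^2r\,dr=a^{-1}(\lambda^2a^2-n^2)E(a)^2,
\]
and $E(a)\neq0$. At a zero of $\lambda a-n$ we thus have $(\lambda a)'=\lambda>0$. So there is at most one such zero, and the hyperbolic radii, if any, form an interval with right endpoint $1$. For the mixed radii $\lambda'<0$, and
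\[
\alpha=\int_{n/\lambda}^1(\lambda^2-n^2r^{-2})^{1/2}dr
\]
has positive derivative with respect to $\lambda$. Hence $\alpha'<0$ there. On the hyperbolic interval $\alpha$ is analytic. Also, for each $l\geq2$, the Neumann problem in the lemma has a nonzero solution exactly at the zeros of an analytic function of $a\in(0,1)$. It therefore suffices to show that for $a$ near $1$ this problem has no such solution, and that $\alpha$ is not constant on the hyperbolic interval.

Suppose first that $j=0$, so that $n\geq1$ and $E>0$. Integrating the equation gives $\int kE\,dy=0$, so every radius is mixed. A nonzero solution for a given $l$ would make $l\lambda$ an eigenvalue of \eqref{mode} with $n$ replaced by $ln$. The first such eigenvalue is strictly less than $l\lambda$, as is seen by inserting the nonconstant function $E$ into the Rayleigh quotient. The second tends to infinity as $a\to1$, while $\lambda\leq n/a$. So there is no nonzero solution for $a$ near $1$.

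Now suppose that $j\geq1$. By the minimax principle $(1-a)\lambda\to j\pi$ as $a\to1$. Hence radii near $1$ are hyperbolic, and $\alpha\to j\pi$. The potential $P$ in \eqref{liouville} is positive, with $\max P\to0$ and $\max P/\min P\to1$. The Dirichlet eigenvalues of $-\partial_S^2+P$ on $[0,\alpha]$ have the form $(i\pi/\alpha)^2+P_i$ for integers $i\geq1$, where $\min P\leq P_i\leq\max P$. By \eqref{liouville} with $\nu=1$, one of them equals $1$. For $a$ near $1$ it must be the $j$th, so
\[
1=(j\pi/\alpha)^2+P_j .
\]
In particular $\alpha>j\pi$, and $\alpha$ is not constant. A nonzero solution for a given $l\geq2$ would similarly give $l^2=(lj\pi/\alpha)^2+P_{lj}$ for $a$ near $1$. Then $P_{lj}=l^2P_j$, which contradicts $\max P/\min P\to1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{NM}]
There are smoothing operators $\mathcal{S}_R$, $R\geq1$, on the space of unknowns with
\[
\|\mathcal{S}_Rh\|_{s+i}\leq C_{s,i}R^i\|h\|_s,\qquad\|h-\mathcal{S}_Rh\|_s\leq C_{s,i}R^{-i}\|h\|_{s+i}.
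\]
They are obtained by extending, convolving with an even kernel whose Fourier transform is a cutoff function, and restricting. The boundary condition on $Z_2$ is restored by subtracting a function affine in $y$, and this projection is bounded in each $C^s$ norm.

We may assume $N\geq1$. Let $R_i=2^{(3/2)^i}$, $w_0=0$, $h_i=h_{w_i}$, and $w_{i+1}=w_i+\mathcal{S}_{R_i}h_i$. As long as the iterates remain in the domain of $\cF$,
\[
\eps+\|w_{i+1}\|_{s+N}\leq C_sR_i^N(\eps+\|w_i\|_{s+N}).
\]
We have $R_0\cdots R_{i-1}\leq R_i^2$, and $R_i$ grows faster than any geometric sequence. Therefore
\begin{equation}\label{crude}
\|\cF(w_i)\|_s+\|h_i\|_s\leq C_s\eps R_i^{3N}\quad\text{for all }s .
\end{equation}

We show by induction that $\|\cF(w_i)\|_0\leq M\eps R_i^{-12}$ for a suitable $M\geq1$. The other constants below do not depend on $M$. The case $i=0$ holds if $M$ is large. Assume the bound up to $i$. Interpolating it with \eqref{crude} at a sufficiently high order gives $\|\cF(w_i)\|_N\leq CM\eps R_i^{-11}$. The same bound then holds for $\|h_i\|_0$, and a second interpolation gives
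\begin{equation}\label{fine}
\|h_i\|_s\leq C_sM\eps R_i^{-10}\quad\text{for all }s .
\end{equation}
Hence $\|w_{i+1}\|_s\leq C_sM\eps$, and $w_{i+1}$ lies in the domain when $M\eps$ is small. Now
\[
\cF(w_{i+1})=\big(\cF(w_i)+\cF'(w_i)h_i\big)-\cF'(w_i)(h_i-\mathcal{S}_{R_i}h_i)+O(\|h_i\|_N^2)
\]
in the $C^0$ norm. We estimate the middle term by \eqref{crude} with $s=4N+18$, and obtain
\[
\|\cF(w_{i+1})\|_0\leq C(M^2\eps^2+\eps)R_i^{-18}=C(M^2\eps+1)\,\eps R_{i+1}^{-12}.
\]
The induction closes if $M\geq2C$ and $M^2\eps\leq1$. By \eqref{fine} the iterates converge in every norm to a zero of $\cF$ with the stated bounds.
\end{proof}

\end{document}
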